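\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[english]{babel}

\def\HH{{\mathbb H}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title{Construction of Pseudomodular Lattices\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Pseudomodular Lattices in Every Dimension}
\institute{}
\maketitle

\begin{abstract}
The pseudomodular groups, discovered by Long and Reid in 2002, are
non-arithmetic Fuchsian lattices with the same cusps as the modular group.
They show that, in the hyperbolic plane, the cusp set of a lattice does not
determine its commensurability class. We settle this question in every
dimension $n\ge 2$: each non-uniform arithmetic lattice of $\HH^n$, for
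instance each Bianchi group, shares its cusp set with non-arithmetic lattices.
Those of covolume at most $v$ fill at least $v^{cv}$ commensurability classes,
which is optimal for manifolds of dimension $n\ge4$, up to the value of $c$.
The proof analyses a Euclidean algorithm made of rational reflections. These
create denominators that the real dynamics does not see, and we follow them
with passive $p$-adic components, as Rotondo, Vall\'ee and Viola do for the
continued logarithm. The extended system gives both the termination of the
algorithm and an invariant that separates the commensurability classes.
\end{abstract}

\section{Introduction}

In a paper of 2002, Long and Reid \cite{LR} introduced the pseudomodular
groups. They start from the \emph{cusp set} of a lattice of hyperbolic
isometries, namely the set of points at infinity that are fixed by its
parabolic elements. This set is $\Q\cup\{\infty\}$ for the modular group, and
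$k\cup\{\infty\}$ for the Bianchi group of an imaginary quadratic field $k$.
Commensurable lattices have the same cusp set, and Long and Reid ask whether
the converse holds. For the plane, they answer in the negative, with a few
non-arithmetic Fuchsian groups whose cusp set is $\Q\cup\{\infty\}$. They cover
the line with ``killer intervals'', on each of which an element of the group
lowers denominators. Each of their groups thus carries its own Euclidean
algorithm.

\smallskip
Lou, Tan and Vo \cite{LTV} obtain infinitely many commensurability classes of
such groups by gluing ideal triangles. McMullen \cite{Mc1,Mc2} exhibits
Fuchsian lattices whose cusp set is the projective line over a real quadratic
field. All these examples are surfaces. For Kleinian groups, and in all higher
dimensions, the question has to our knowledge remained open. In particular, we
know of no earlier non-arithmetic lattice with the cusp set of a Bianchi group.
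(See \cite{Re} for a survey of related commensurability questions.)

\smallskip
We answer the question in every dimension. Consider any non-uniform arithmetic
lattice $\Lambda$ of the hyperbolic space $\HH^n$. A non-arithmetic lattice
with the same cusp set will be called \emph{pseudomodular}. Let
$\Pi_\Lambda(v)$ be the number of commensurability classes that contain a
torsion-free lattice of this kind, with covolume at most $v$. We prove that,
for some $c>0$ and all large $v$,
\begin{equation}\label{main}
\Pi_\Lambda(v)\ge v^{cv}\quad(n\ge2),\qquad\qquad
\log \Pi_\Lambda(v)=\Theta(v\log v)\quad(n\ge4).
\end{equation}
For $n\ge4$, a single cusp set therefore carries, on the logarithmic scale, as
many classes as there are hyperbolic manifolds altogether \cite{BGLM}. We also
show that the other symmetric spaces of rank one have no pseudomodular
lattices.

\smallskip
Our candidates come from a known construction. One cuts an arithmetic manifold
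along totally geodesic hypersurfaces, made disjoint by a congruence condition
as in Millson \cite{Mi}, and turns the cuts into mirrors. This is the
``inbreeding'' of Agol \cite{Ag} and of Belolipetsky and Thomson \cite{BT}. It
produces lattices of rational matrices \cite{Th}, whose non-arithmeticity can
be read on the denominators of their traces \cite{Mila}. All their cusps are
rational. To prove that all rational points are cusps, one aims a geodesic at
such a point, and must show that it meets only finitely many mirrors.

\medskip
The real geometry does not suffice for this. The size of the target decreases
between two mirrors, but each reflection may multiply it by a denominator.
Moreover, for $n\ge5$ the mirrors always enter the cusps, where a geodesic may
undergo arbitrarily many reflections in a bounded time.

\medskip
Rotondo, Vall\'ee and Viola \cite{RVV} meet an obstacle of the same nature with
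the Continued Logarithm Algorithm, which creates extra powers of $2$. They let
the same matrices act on a second, dyadic, component. The real component alone
selects the branches, the dyadic one records the extra factors, and the true
size of a rational is the product of the two contributions. We carry this idea
over to our setting, where we need a bound for every input and not an average.
We place the mirrors far apart (inbreeding was designed to bring them close
together), and we prove that a whole burst of reflections in a cusp costs no
more than a single reflection. The real contraction then dominates the $p$-adic
growth.

\medskip
The count in \eqref{main} follows the scheme of Gelander and Levit \cite{GL},
who assemble pieces along Schreier graphs. They recognise their pieces because
these are incommensurable, whereas ours all come from one arithmetic manifold.
Here the $p$-adic component serves a second time: the closed geodesics along
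which it grows fastest reveal the position of the mirrors.

\paragraph{\bf\em Plan of the paper and notation.}
Section 2 builds the mirrors, the lattices and the algorithm. Section 3 adds
the $p$-adic components, proves termination, and studies the periodic
executions. Section 4 separates the commensurability classes and ends with the
main result, Theorem \ref{thm1}.

\smallskip
Two subgroups are \emph{commensurable} if their intersection has finite index
in both. A \emph{commensurability class} also allows conjugation. The
commensurator $\Comm(\Gamma)$ is the group of isometries $g$ for which
$g\Gamma g^{-1}$ and $\Gamma$ are commensurable. The $p$-adic absolute value is
$|\cdot|_p$, and for a vector it is the maximum over the coordinates.

A locally finite family of disjoint hyperplanes cuts $\HH^n$ into components.
Their closures are its \emph{chambers}, and the hyperplanes that bound a
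chamber are its \emph{faces}. We use three classical facts (see \cite{VS}). The
reflections in the faces of a chamber generate a discrete group, which is the
free product of these groups of order two, and admits the chamber as a
fundamental domain (Poincar\'e's theorem). Each cusp of a lattice is fixed by a
non-trivial unipotent element of the lattice. Finally, a ray that eventually
leaves each compact subset of the quotient by a lattice ends at a cusp.

\section{The folding algorithm and its lattices.}

We first choose coordinates and a family of well separated rational
hyperplanes. We then describe the algorithm, together with an operation that
produces lattices on which it runs.

\paragraph{\bf\em The rational model.}
Let $V$ be a rational vector space with a symmetric bilinear form
$(\cdot,\cdot)$ of signature $(n,1)$, $n\ge2$, that has a non-zero isotropic
vector. The space $\HH^n$ is one sheet of
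$\{z\in V\otimes\R\mid (z,z)=-1\}$, and its isometry group $G$ consists of the
orthogonal maps that preserve this sheet. The points at infinity are the
isotropic lines, and ${\cal C}$ denotes the set of the rational ones. The
stabiliser in $G$ of a $\Z$-lattice $L\subset V$ is a lattice of $G$
\cite{BHC}, and different choices of $L$ give commensurable groups. Up to
conjugation, every non-uniform arithmetic lattice of $\HH^n$ is commensurable
with such a stabiliser \cite{LM,VS}.

\smallskip
Fix an integer $N\ge2$. (The reader may take $N=2$, and then only a dyadic
component appears.) As $V$ is isotropic, we may choose an orthogonal sum
$$L=(\Z u\oplus\Z u')\perp L_0,\qquad (u,u)=(u',u')=0,\quad (u,u')=1,$$
with $L_0$ even and positive definite. Fix $u_0\in L_0\setminus\{0\}$ and write
$(u_0,u_0)=2d$. We are free to multiply the form by a prime beforehand, and so
we may assume that $Nd$ is not a square. We select the sheet $\HH^n$ whose cone
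has $u'$ in its closure. Coordinates are taken in a basis of $L$. We write
$G_N$ for the group of elements of $G$ with entries in $\Z[1/N]$, and
$\Lambda_m$ for the lattice of integral elements of $G$ that are congruent to
the identity modulo $m$.

\paragraph{\bf\em Walls.}
A vector $e\in L$ with $(e,e)=2N$ defines a hyperplane $H_e=e^\perp\cap\HH^n$
and a reflection $r_e\in G_N$,
\begin{equation}\label{refl}
r_e(x)=x-\frac{(x,e)}{N}\,e .
\end{equation}
Only finitely many of these hyperplanes meet a given compact set. If
$e'\ne\pm e$ and $|(e,e')|\ge2N$, then $H_e$ and $H_{e'}$ are disjoint, and the
hyperbolic cosine of their distance is $|(e,e')|/(2N)$.

We start from five such vectors. With $s_i=2N+4N^2(i-2)$, let
$$e_1=Nu+u',\qquad e_i=u+s_iu_0+(N-ds_i^2)\,u'\quad(2\le i\le5).$$
They satisfy $(e_1,e_1)=2N$ and, for $i,j\ge2$,
$$(e_1,e_i)=1+N^2-Nds_i^2,\qquad (e_i,e_j)=2N-d(s_i-s_j)^2 .$$
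Define the integer $a$ and the length $R$ by
\begin{equation}\label{defR}
a:=-(e_1,e_2)=4dN^3-N^2-1,\qquad \cosh R=\frac a{2N}.
\end{equation}
As $a\ge N^3+1$ and $16dN^4-2N>a$, we have
\begin{equation}\label{prod}
\gcd(a,N)=1,\qquad R\ge2\log N,\qquad
(e_i,e_j)<-a\ \ \hbox{ if } i\ne j,\ \{i,j\}\ne\{1,2\}.
\end{equation}
A \emph{wall of type $i$} is a hyperplane $H_e$ where $e\in L$ satisfies
$(e,e)=2N$ and $e\equiv e_i \pmod{mL}$. The group $\Lambda_m$ permutes the
walls of each type. Two walls $H_e,H_{e'}$ are called \emph{parallel} when
$(e,e')=2N$; this includes the case $e=e'$.

\begin{proposition}\label{walls}
For $m$ large enough, the following holds.
\begin{itemize}
\item[$(a)$] Two walls of the same type are parallel, or at distance larger
than $2R$.
\item[$(b)$] Two walls $H_e,H_{e'}$ of different types are at distance at least
$R$. In case of equality, their types are $1$ and $2$, and $(e,e')=-a$.
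\item[$(c)$] Each wall has a single vector and a single type. The walls are
disjoint, and one of their chambers, denoted by $P_0$, has
$H_{e_1},\ldots,H_{e_5}$ among its faces.
\end{itemize}
\end{proposition}

\begin{proof}
If $e$ and $e'$ have types $i$ and $j$, then $(e,e')\equiv(e_i,e_j)\pmod m$.
For large $m$, this leaves two cases: $(e,e')=(e_i,e_j)$, or
$|(e,e')|>2N\cosh 2R$. With \eqref{prod}, this proves everything except the
existence of $P_0$.

For $i\ne j$, the vector $e_i+e_j$ has a negative square and a positive product
with $u'$. Its product with every $z\in\HH^n$ is then positive. Hence the five
half-spaces $\{(z,e_i)\le0\}$ are pairwise disjoint. Choose an open ball $U$
that meets the five hyperplanes $H_{e_i}$. Only finitely many $e\in L$ with
$(e,e)=2N$ have $H_e\cap U\neq\emptyset$, so that no other wall meets $U$ when
$m$ is large. The convex set $\{z\in U\mid (z,e_i)>0 \hbox{ for all } i\}$ then
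lies in one chamber, and its closure meets each $H_{e_i}$. \qed
\end{proof}

From now on, $m$ is fixed, and we write $H_i$ and $r_i$ for $H_{e_i}$ and
$r_{e_i}$.

\paragraph{\bf\em Description of the algorithm.}
We say that a lattice $\Gamma$ of $G$, contained in $G_N$, is \emph{folded} if
it comes with two objects. The first is a $\Gamma$-invariant, locally finite
family of disjoint hyperplanes, the \emph{folds}, whose chambers are called
\emph{tiles}. The second is a continuous map $\varphi:\HH^n\to\HH^n$ such that:
\begin{itemize}
\item[(F1)] on each tile $C$, the map $\varphi$ coincides with an element
$\varphi_C$ of $G_N$;
\item[(F2)] if two tiles $C,C'$ share the fold $F$, then $\varphi(F)$ is a wall
$H_e$, and $\varphi_{C'}=r_e\,\varphi_C$;
\item[(F3)] for each $\gamma\in\Gamma$, there is $\theta(\gamma)\in\Lambda_m$
with $\varphi\circ\gamma=\theta(\gamma)\circ\varphi$.
\end{itemize}
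In (F2), we say that $r_e$ is \emph{attached} to $F$, and we give $F$ the type
of $H_e$. The group $\Gamma$ preserves types by (F3), and $\varphi$ is
$1$-Lipschitz by (F1). The lattice $\Lambda_m$ is folded, with no folds and
$\varphi={\rm id}$.

\smallskip
The input of the \emph{folding algorithm} is a point $\xi$ at infinity. The
algorithm follows a unit speed ray $z(t)$ that starts in the interior of a tile
$C_0$ and ends at $\xi$. The ray crosses folds at times $t_1<t_2<\cdots$ and
enters tiles $C_1,C_2,\ldots$ After $j$ steps, the current point is
$\xi_j:=\varphi_{C_j}\xi$, so that each step applies one reflection
\eqref{refl}. The algorithm \emph{terminates} if there are finitely many
crossings.

\paragraph{\bf\em Adding mirrors.}
The next result builds new folded lattices from old ones.

\begin{proposition}\label{mirror}
Let $\Delta$ be a folded lattice with map $\varphi$. Let ${\cal M}$ be a
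$\Delta$-invariant family of hyperplanes that are disjoint from the folds, and
that $\varphi$ maps onto walls. Then ${\cal M}$ is a locally finite family of
disjoint hyperplanes. Let $P$ be one of its chambers, $\Delta_P$ the stabiliser
of $P$ in $\Delta$, and $W$ the group generated by the reflections in the faces
of $P$. Then
$$\Gamma:=W\rtimes\Delta_P$$
is a folded lattice, with $\covol(\Gamma)\le\covol(\Delta)$. It permutes the
$W$-translates of $P$, and the stabiliser of $P$ in $\Gamma$ is $\Delta_P$. Its
folds are the $W$-translates of the faces of $P$ and of the folds of $\Delta$
that lie in $P$. Its map agrees with $\varphi$ on $P$.
\end{proposition}

\begin{proof}
A member of ${\cal M}$ lies inside a tile $C$, and has the form
$\varphi_C^{-1}H_e$. So the folds and the members of ${\cal M}$ form together a
locally finite family of disjoint hyperplanes. The reflection in
$\varphi_C^{-1}H_e$ is $\varphi_C^{-1}r_e\varphi_C$, which belongs to $G_N$.

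By Poincar\'e's theorem, $P$ is a fundamental domain for $W$. The group
$\Delta_P$ normalises $W$ and meets it trivially. Thus $\Gamma$ permutes the
sets $wP$, with the discrete stabiliser $\Delta_P$. It is therefore discrete,
and $\Gamma\backslash\HH^n=\Delta_P\backslash P$. The $\Delta$-translates of
the interior of $P$ are disjoint or equal, so that this quotient has volume at
most $\covol(\Delta)$.

Let $\psi:\HH^n\to P$ be the map equal to $w^{-1}$ on $wP$. It satisfies
$\psi\circ(w\delta)=\delta\circ\psi$ for $w\in W$ and $\delta\in\Delta_P$. Then
$\varphi\circ\psi$ satisfies (F1) and (F3) for the announced folds, and it
inherits (F2) along the translates of the old folds. Along the translate by $w$
of a face $\varphi_C^{-1}H_e$, it changes from $\varphi_Cw^{-1}$ to
$\varphi_C(\varphi_C^{-1}r_e\varphi_C)w^{-1}=r_e\varphi_Cw^{-1}$, which is
again (F2). \qed
\end{proof}

\section{The extended system.}

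In this section, $\Gamma$ is any folded lattice. We follow each execution at
the real place and at the finite places simultaneously, and compare the two
rates.

\paragraph{\bf\em Extension of the system, and height.}
A point $\xi\in{\cal C}$ is spanned by a vector $x\in V$, which we also view in
each space $V\otimes\Q_p$. As in \cite{RVV}, the real component selects the
reflections, and the $p$-adic components undergo them. For $z\in\HH^n$, the
\emph{height}
\begin{equation}\label{height}
\Ht(z,\xi):=|(z,x)|\cdot\prod_p|x|_p
\end{equation}
does not depend on the choice of $x$, by the product formula. It equals
$|(z,x)|$ when $x$ is primitive in $L$. It is invariant under $\Lambda_m$, and
bounded away from $0$ when $z$ stays in a compact set.

The real factor of \eqref{height} is invariant under the simultaneous action of
$G$ on $z$ and $x$. It is multiplied by $e^{-t}$ when $z$ moves a distance $t$
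towards $\xi$. The other factors do not depend on $z$. They change only at a
reflection, and only for the primes that divide $N$.

\paragraph{\bf\em Growth of the $p$-adic components.}
The number of reflections along a segment is not bounded in terms of its
length. Their common denominator is.

\begin{proposition}\label{denom}
Consider a geodesic segment of length $\ell$, not contained in a fold. Let $g$
be the ordered product of the reflections attached to the folds that it meets.
Let $R'\in[R,2R]$ be such that consecutive crossings of different types are at
least $R'$ apart; this always holds for $R'=R$. Then the matrices $N^kg$ and
$N^kg^{-1}$ are integral for $k=\lfloor \ell/R'\rfloor+1$.
\end{proposition}

\begin{proof}
As $\varphi$ is $1$-Lipschitz, two crossings at distance $t$ give two walls at
distance at most $t$. So $R'=R$ is admissible, by Proposition \ref{walls}$(b)$.

Cover the segment by $k$ consecutive half-open intervals of length $R'$. The
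crossings of one interval have the same type, and their walls are at distance
less than $2R$. These walls are thus pairwise parallel: the set $E$ of their
vectors satisfies $(e,e')=2N$ for all $e,e'\in E$. Consider
$$L_E:=\{x\in N^{-1}L\mid (x,e)\in\Z\ \hbox{ for all } e\in E\}\supset L .$$
For $x\in L_E$ and $e,e'\in E$, formula \eqref{refl} gives
$$r_e(x)\in N^{-1}L,\qquad (r_e(x),e')=(x,e')-2(x,e)\in\Z .$$
So each $r_e$ with $e \in E$ preserves $L_E$. Any product of these reflections,
whatever its length and its order, then maps $L$ into $N^{-1}L$. We multiply
the contributions of the $k$ intervals. \qed
\end{proof}

\paragraph{\bf\em Termination on rational inputs.}
The real factor decreases at rate $1$, and the other factors grow together at
rate at most $(\log N)/R\le1/2$. It remains to see that a reflection cannot
occur at a small height.

\begin{proposition}\label{term}
On an input $\xi\in{\cal C}$, with initial height
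$h_0:=\Ht(\varphi(z(0)),\xi_0)$, all the crossing times satisfy
$$t_j\le 2\log h_0+\log(2N^3),$$
and the algorithm terminates. The cusp set of $\Gamma$ is exactly ${\cal C}$.
\end{proposition}

\begin{proof}
Let $z_j:=\varphi(z(t_j))=\varphi_{C_j}z(t_j)$. By (F2), we have
$\varphi_{C_j}=g\,\varphi_{C_0}$, where $g$ is the product of reflections along
$z([0,t_j])$. Proposition \ref{denom} and \eqref{prod} give
\begin{equation}\label{upper}
\Ht(z_j,\xi_j)\le e^{-t_j}\,N^{1+t_j/R}\,h_0\le N e^{-t_j/2}\,h_0 .
\end{equation}
The point $z_j$ lies on a wall $H_e$. Let $x\in L$ be a primitive vector of
$\xi_j$. The crossing is transversal, so that $\xi_j$ is not on the boundary of
$H_e$, and $(x,e)$ is a non-zero integer. The orthogonal projection $x'$ of $x$
on $e^\perp$ satisfies $(x',x')=-(x,e)^2/(2N)$. The reversed Cauchy--Schwarz
inequality then gives
\begin{equation}\label{lower}
\Ht(z_j,\xi_j)=|(z_j,x')|\ge |(x',x')|^{1/2}\ge(2N)^{-1/2}.
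\end{equation}
The bound on $t_j$ follows from \eqref{upper} and \eqref{lower}. The folds are
locally finite, so there are finitely many crossings.

After the last crossing, $\varphi(z(t))$ is a ray directed towards a fixed
point of ${\cal C}$, whose height tends to $0$. This ray eventually leaves each
compact subset of $\Lambda_m\backslash\HH^n$. By (F3), $\varphi$ induces a
continuous map $\Gamma\backslash\HH^n\to\Lambda_m\backslash\HH^n$. Hence $z(t)$
eventually leaves each compact subset of $\Gamma\backslash\HH^n$, and $\xi$ is
a cusp of $\Gamma$.

Conversely, a cusp of $\Gamma$ is fixed by a unipotent $\gamma\ne1$ of
$\Gamma$. It is the image of the rational matrix $(\gamma-1)^2$, and belongs to
${\cal C}$. \qed
\end{proof}

\paragraph{\bf\em Periodic executions.}
Fix a prime $p$ that divides $N$, and let $\nu:=|N|_p^{-1}>1$. For a loxodromic
$\gamma\in G_N$, let $\ell(\gamma)$ be its translation length, and
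$\rho(\gamma)$ the largest $p$-adic absolute value of its eigenvalues. We call
$\gamma$ \emph{fast} if
$$\rho(\gamma)\ge\nu^{\,\ell(\gamma)/R}.$$
This property depends only on the characteristic polynomial, and passes to
positive powers.

The basic example is $\gamma_0:=r_1r_2$. It translates by $2R$ along the line
$A$ perpendicular to $H_1$ and $H_2$. Its eigenvalues are $1$ and
$\mu^{\pm1}$, with
\begin{equation}\label{mu}
\mu+\mu^{-1}=2\cosh 2R=\frac{a^2}{N^2}-2 .
\end{equation}
As $a$ is prime to $N$, we get $\rho(\gamma_0)=\nu^2$, and $\gamma_0$ is fast.

\smallskip
A \emph{bridge} of $\Gamma$ is a segment of length $R$ that lies in a tile and
has its ends on folds of different types. By Proposition \ref{walls}$(b)$, the
map $\varphi$ sends it onto the common perpendicular of a wall of type $1$ and
a wall of type $2$. In particular, a bridge is perpendicular to its two folds.

\begin{proposition}\label{fast}
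The axis of a fast element of $\Gamma$ contains a bridge.
\end{proposition}

\begin{proof}
Let $\gamma\in\Gamma$ be fast. For a tile $C$ and $k\ge1$, property (F3) gives
\begin{equation}\label{cocycle}
\varphi_{\gamma^kC}\,\gamma^k=\theta(\gamma^k)\,\varphi_C .
\end{equation}
If the axis lies in a fold, or meets no fold, then $\gamma^2$ preserves a tile.
By \eqref{cocycle}, it is conjugate to an element of $\Lambda_m$, so that
$\rho(\gamma)=1$, which is excluded. The axis thus crosses folds, and the
crossings and their types form a periodic pattern.

Suppose that the axis contains no bridge. Consecutive crossings of different
types are then more than $R$ apart. By periodicity, they are at least $R'$
apart, for some $R'\in(R,2R]$. Choose a point $z$ of the axis in the interior
of a tile $C$, and let $g_k$ be the product of reflections along
$[z,\gamma^kz]$. We have $\varphi_{\gamma^kC}=g_k\varphi_C$, and
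\eqref{cocycle} becomes
$$\varphi_C\,\gamma^k\varphi_C^{-1}=g_k^{-1}\,\theta(\gamma^k).$$
The matrix $\theta(\gamma^k)$ is integral, so Proposition \ref{denom} yields
$\rho(\gamma)^k\le\nu^{\,1+k\ell(\gamma)/R'}$. When $k\to\infty$, we obtain
$\rho(\gamma)\le\nu^{\,\ell(\gamma)/R'}<\nu^{\,\ell(\gamma)/R}$, a
contradiction. \qed
\end{proof}

\section{Commensurability Analysis}

We now build a large family of folded lattices, each with few orbits of
bridges. Proposition \ref{fast} then bounds their commensurators, and this
leads to the final count.

\paragraph{\bf\em A family of lattices.}
We apply Proposition \ref{mirror} twice. We first start from $\Lambda_m$, take
all the walls of types $3,4,5$ as mirrors, and select their chamber $P_1$ that
contains $P_0$. This gives a folded lattice
$$\Delta=W_1\rtimes\Theta,$$
where $\Theta$ is the stabiliser of $P_1$ in $\Lambda_m$. Its tiles are the
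sets $wP_1$ with $w\in W_1$, and its folds have types $3,4,5$. The subgroup
$K:=\langle r_3,r_4,r_5\rangle$ of $W_1$ is a free product of three groups of
order two. Send the reflection in each face of $P_1$ of type $i$ to $r_i$, and
send $\Theta$ to $1$. As $W_1$ is a free product and $\Theta$ preserves types,
this defines a homomorphism $\pi:\Delta\to K$, which is the identity on $K$.

\smallskip
Now let $B$ be a subgroup of finite index in $K$. The lattice
$\Delta_B:=\pi^{-1}(B)$ contains $\Theta$, and it is folded, with the folds and
the map of $\Delta$. Let ${\cal M}_B$ consist of the $\Delta_B$-translates of
the walls of types $1$ and $2$ that lie in $P_1$. These hyperplanes avoid the
folds, and they are mapped onto walls, by (F3). Let $P_B$ be the chamber of
${\cal M}_B$ that contains $P_0$. Proposition \ref{mirror} gives a folded
lattice
$$\Gamma_B=W_B\rtimes(\Delta_B)_{P_B}.$$
Its folds of types $1$ and $2$ are exactly the $W_B$-translates of the faces of
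$P_B$. The reflections in these folds belong to $\Gamma_B$.

\begin{proposition}\label{family}
Let $S$ be the stabiliser of $e_1$ in $\Lambda_m$. For every $B$:
\begin{itemize}
\item[$(a)$] $\covol(\Gamma_B)\le[K:B]\,\covol(\Lambda_m)$;
\item[$(b)$] $\Gamma_B$ contains $S$ and $\gamma_0$, and is not arithmetic;
\item[$(c)$] $\Gamma_B\cap K=B$.
\end{itemize}
\end{proposition}

\begin{proof}
Assertion $(a)$ follows from Proposition \ref{mirror}.

$(b)$ The walls $H_1,H_2$ are faces of $P_B$, so $\gamma_0\in W_B$. The group
$S$ preserves $H_1$ and each of its sides. It thus preserves $P_0$ and $P_1$,
lies in $\Theta\subset\Delta_B$, and preserves $P_B$. By \eqref{mu}, the number
$\mu+\mu^{-1}$ is not an algebraic integer. But $\mu^{\pm1}$ are eigenvalues of
${\rm Ad}\,\gamma_0$, and the adjoint eigenvalues in an arithmetic lattice are
algebraic integers.

$(c)$ Let $w\in K$. The members of ${\cal M}_B$ that lie in $wP_1$ are images
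of walls under $w$, and they avoid the interior of $wP_0$. For
$i\in\{3,4,5\}$, the sets $wP_0$ and $wr_iP_0$ share the face $wH_i$, which is
disjoint from the members of ${\cal M}_B$. By induction on the word length, all
the sets $wP_0$ with $w\in K$ lie in $P_B$. So each $w\in K$ sends an interior
point of $P_B$ to an interior point of $P_B$.

If $w\in B$, then $w\in\Delta_B$ permutes the chambers of ${\cal M}_B$. It thus
preserves $P_B$ and belongs to $\Gamma_B$. If $w\in\Gamma_B\cap K$, then $w$
permutes the $W_B$-translates of $P_B$. It thus preserves $P_B$ and belongs to
$\Delta_B$, so that $w=\pi(w)\in B$. \qed
\end{proof}

With Proposition \ref{term}, each $\Gamma_B$ is already pseudomodular.

\paragraph{\bf\em Bridges and commensurators.}
In the sequel, ``bounded'' means bounded independently of $B$.

\begin{proposition}\label{bridges}
The number of $\Gamma_B$-orbits of bridges is bounded. For each radius, the
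number of bridges of $\Gamma_B$ that meet a ball of this radius is bounded.
\end{proposition}

\begin{proof}
Let ${\cal P}$ be the set of common perpendiculars of length $R$ between a wall
of type $1$ and a wall of type $2$. They come from pairs $(e,e')\in L^2$ with a
fixed non-degenerate Gram matrix. By Witt's theorem, the complex pairs with
this Gram matrix form a single closed orbit of the orthogonal group. The
integral points of a closed orbit of a reductive $\Q$-group fall into finitely
many orbits of its integral points \cite[Theorem 6.9]{BHC}. So
$\Lambda_m\backslash{\cal P}$ is finite.

Associate with a bridge $\beta$ the class of $\varphi(\beta)$ in
$\Lambda_m\backslash{\cal P}$. By (F3), it only depends on the
$\Gamma_B$-orbit of $\beta$. We show that it determines this orbit. Let
$\beta,\beta'$ have the same class. With the action of $W_B$, we may assume
that both lie in $P_B$. Their ends lie on members of ${\cal M}_B$, and they
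cross no fold of $\Delta$. Hence $\beta=\delta\beta_0$ and
$\beta'=\delta'\beta_0'$, where $\delta,\delta'\in\Delta_B$, and where
$\beta_0,\beta_0'\in{\cal P}$ lie in the interior of $P_1$. By (F3) for
$\Delta$, the equality of the classes means that $\beta_0'=\lambda\beta_0$ for
some $\lambda\in\Lambda_m$. This $\lambda$ must preserve the chamber $P_1$, so
$\lambda\in\Theta\subset\Delta_B$. The element $\delta'\lambda\delta^{-1}$ of
$\Delta_B$ sends $\beta$ to $\beta'$. As their midpoints are interior to $P_B$,
it preserves $P_B$ and belongs to $\Gamma_B$. This proves the first assertion.

The open ball of radius $R/2$ around the midpoint of a bridge meets no fold.
Otherwise, some wall would be at distance less than $R$ from a wall of type $1$
and from a wall of type $2$. All the bridges whose midpoints are in this ball
thus lie in one tile, and $\varphi$ maps them injectively into ${\cal P}$.
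Their number is bounded, since $\Lambda_m$ is discrete and
$\Lambda_m\backslash{\cal P}$ is finite. So any open ball of radius $R/4$
contains the midpoints of a bounded number of bridges. The second assertion
follows by covering. \qed
\end{proof}

\begin{proposition}\label{comm}
Let $X_B$ be the set of all $g\in G$ such that $g\Gamma_{B'}g^{-1}$ is
commensurable with $\Gamma_B$ for some subgroup $B'$ of finite index in $K$.
There is an integer $b$, independent of $B$, such that $X_B$ is a union of at
most $b$ cosets $\Gamma_Bg$. In particular,
$[\Comm(\Gamma_B):\Gamma_B]\le b$.
\end{proposition}

\begin{proof}
The group $S$ acts on $H_1$ with finite covolume \cite{BHC}. (For $n=2$, this
uses that $e_1^\perp$, with its diagonal form $\langle-2N,2d\rangle$, is
anisotropic, which is why $Nd$ was chosen non-square.) The $S$-orbit of the
point $A\cap H_1$ thus contains $n$ points $o_1,\ldots,o_n$ that span $H_1$.
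Let $A_j$ be the line perpendicular to $H_1$ at $o_j$. It is the axis of an
$S$-conjugate $\gamma_j$ of $\gamma_0$. These data do not depend on $B$, and
the fast elements $\gamma_j$ belong to all the lattices of the family.

For $i\neq j$, the segment $[o_i,o_j]$ is the unique common perpendicular of
$A_i$ and $A_j$. An isometry that preserves each $A_j$ then fixes each $o_j$,
and equals $1$ or $r_1$. So the tuple $(gA_1,\ldots,gA_n)$ determines $g\in G$
up to two choices.

Let $g\in X_B$. A positive power of $g\gamma_jg^{-1}$ belongs to $\Gamma_B$ and
is fast. By Proposition \ref{fast}, the line $gA_j$ contains a bridge. The
reflections in the two folds at the ends of this bridge belong to $\Gamma_B$
and preserve the line. Hence $gA_j$ is a union of bridges.

The set $X_B$ is invariant under left multiplication by $\Gamma_B$. We may thus
assume that $go_1$ lies on a bridge taken from a fixed system of
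representatives of the orbits. The size of this system is bounded, by
Proposition \ref{bridges}. Each line $gA_j$ extends a bridge that passes
through $go_j$, and the distance from $go_j$ to $go_1$ is a constant. By
Proposition \ref{bridges} again, the number of possible tuples
$(gA_1,\ldots,gA_n)$ is bounded. Finally, $\Comm(\Gamma_B)\subset X_B$. \qed
\end{proof}

\paragraph{\bf\em Final result on cusp sets.}
We can now state and prove the estimates \eqref{main}.

\begin{theorem}\label{thm1}
Let $n\ge2$, and let $\Lambda$ be a non-uniform arithmetic lattice of
isometries of $\HH^n$. There is $c>0$ such that, for all large $v$, there exist
at least $v^{cv}$ lattices of covolume at most $v$ that
\begin{itemize}
\item[$(i)$] have the same cusp set as $\Lambda$,
\item[$(ii)$] are non-arithmetic, torsion-free and orientation-preserving,
\item[$(iii)$] belong to pairwise distinct commensurability classes.
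\end{itemize}
For $n\ge4$, one has $\log\Pi_\Lambda(v)=\Theta(v\log v)$.

In particular, for each imaginary quadratic field $k$, the group
${\rm PSL}_2(k)$ contains non-arithmetic lattices of ${\rm PSL}_2(\C)$ with
cusp set $k\cup\{\infty\}$, in infinitely many commensurability classes.
\end{theorem}

\begin{proof}
After a conjugation, $\Lambda$ is commensurable with a group $\Lambda_m$ of
Section 2. By Proposition \ref{term}, the lattices $\Lambda$, $\Lambda_m$ and
$\Gamma_B$ all have the cusp set ${\cal C}$.

The words of even length form a free subgroup of rank $2$ and index $2$ in $K$.
This free group has at least $j!$ subgroups of index $j$: let one generator act
on $\{1,\ldots,j\}$ by a fixed $j$-cycle and the other by any permutation, and
take the stabiliser of $1$. By Proposition \ref{family}, we obtain $j!$
distinct non-arithmetic lattices $\Gamma_B$, with covolume $O(j)$.

We bound the number of those that lie in the class of a given $\Gamma_B$. If
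$\Gamma_{B'}$ is one of them, then $g\Gamma_{B'}g^{-1}$ is commensurable with
$\Gamma_B$, where $g$ is one of at most $b$ fixed representatives of
$\Gamma_B\backslash X_B$. The group $g\Gamma_{B'}g^{-1}$ has index at most $b$
in its commensurator, which is $\Comm(\Gamma_B)$. The latter is a lattice of
covolume $O(j)$, by Proposition \ref{comm}. Gelander \cite{Ge} proves that a
lattice of covolume $v$ in a given connected non-compact simple Lie group is
generated by $O(v)$ elements. Applied to the orientation-preserving subgroup,
this shows that $\Comm(\Gamma_B)$ has $O(j)$ generators. It then has $e^{O(j)}$
actions on sets with at most $b$ elements, and so $e^{O(j)}$ subgroups of index
at most $b$. There are thus $e^{O(j)}$ possibilities for $\Gamma_{B'}$, and our
lattices fill at least $j!\,e^{-O(j)}$ classes.

Fix an odd prime $q$ that does not divide $N$. The kernel of the reduction of
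$\Gamma_B$ modulo $q$ has bounded index. It consists of matrices of determinant
$1$, and it is torsion-free by Minkowski's lemma. It has the same cusp set and
the same class as $\Gamma_B$. Choosing $j$ proportional to $v$ proves the first
assertion.

For $n\ge4$, there are at most $v^{O(v)}$ complete hyperbolic $n$-manifolds of
volume at most $v$ \cite{BGLM}. This gives the second assertion.

Finally, take for $\Lambda$ the Bianchi group of $k$. A M\"obius map that
preserves $k\cup\{\infty\}$ belongs to ${\rm PGL}_2(k)$. On a finitely
generated subgroup of ${\rm PGL}_2(k)$, the determinant takes finitely many
values in $k^*/k^{*2}$, and its kernel lies in ${\rm PSL}_2(k)$. \qed
\end{proof}

\paragraph{\bf\em About the other spaces of rank one.}
Our lattices are distinguished from arithmetic ones by their denominators. In
the other symmetric spaces of rank one, known rigidity theorems forbid
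denominators: every lattice has a subgroup of finite index whose adjoint traces
are algebraic integers. For the quaternionic spaces and the Cayley plane, this
follows from arithmeticity \cite{Co,GS}. For the complex hyperbolic spaces of
complex dimension at least $2$, it is proved in \cite{BFMS,BU}, building on
\cite{EG}. A short argument then completes the picture.

\begin{proposition}
Let $X$ be a non-compact symmetric space of rank one, other than a real
hyperbolic space, and let $\Lambda$ be a non-uniform arithmetic lattice of
isometries of $X$. Every lattice $\Gamma$ with the same cusp set is
commensurable with $\Lambda$.
\end{proposition}

\begin{proof}
There is an absolutely simple adjoint $\Q$-group ${\bf G}$, with Lie algebra
$\mathfrak g$ over $\Q$, such that $\Lambda$ is commensurable with
${\bf G}(\Z)$, and its cusps correspond to the proper parabolic $\Q$-subgroups.
Passing to finite index, we assume that $\Gamma\subset{\bf G}(\R)$, and that
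its adjoint traces are algebraic integers.

An element $\gamma\in\Gamma$ permutes the parabolic $\Q$-subgroups. For any
automorphism $\sigma$ of $\C$, the element $\gamma^{-1}\sigma(\gamma)$ thus
normalises each of them, and lies in their intersection. This intersection is
normalised by the Zariski dense group ${\bf G}(\Q)$, so it is trivial. Hence
$\Gamma\subset{\bf G}(\Q)$, and its traces on $\mathfrak g$ lie in $\Z$.

By Borel's density theorem and Burnside's theorem, $\Gamma$ spans
${\rm End}(\mathfrak g)$. The trace form is non-degenerate, so the $\Z$-span of
$\Gamma$ is finitely generated, and $\Gamma$ preserves a $\Z$-lattice of
$\mathfrak g$. Being of finite covolume, it has finite index in the stabiliser
of this $\Z$-lattice, which is commensurable with $\Lambda$. \qed
\end{proof}

\paragraph{\bf\em Conclusions and Extensions.}
In rank one, the cusp set of a non-uniform arithmetic lattice determines its
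commensurability class exactly when the space is not real hyperbolic. The proof
of Proposition \ref{term} only needs $R>\log N$, and this threshold cannot be
lowered. Indeed, the hyperplanes defined by $u+Nu'$ and $Nu+u'$ are at distance
$\log N$. The product of their reflections is loxodromic and fixes the rational
lines of $u$ and $u'$, which cannot be cusps of a discrete group that contains
it.

\smallskip
Our lattices have large covolume. We do not know whether, for $n=2$ or $n=3$,
infinitely many pseudomodular classes occur with bounded covolume. It would
also be interesting to study the folding algorithm on average, with transfer
operators as in \cite{RVV}. We expect its mean cost to be governed by the
difference between a real and a $p$-adic Lyapunov exponent.

\begin{thebibliography}{99}

\bibitem{Ag} Ian Agol. Systoles of hyperbolic 4-manifolds.
arXiv:math/0612290, 2006.

\bibitem{BFMS} Uri Bader, David Fisher, Nicholas Miller and Matthew Stover.
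Arithmeticity, superrigidity and totally geodesic submanifolds of
${\rm SU}(1,n)$. Invent. Math., vol. 233, 2023.

\bibitem{BU} Gregorio Baldi and Emmanuel Ullmo. Special subvarieties of
non-arithmetic ball quotients and Hodge theory. Ann. of Math., vol. 197, 2023.

\bibitem{BT} Mikhail Belolipetsky and Scott Thomson. Systoles of hyperbolic
manifolds. Algebr. Geom. Topol., vol. 11, 2011.

\bibitem{BHC} Armand Borel and Harish-Chandra. Arithmetic subgroups of
algebraic groups. Ann. of Math., vol. 75, 1962.

\bibitem{BGLM} Marc Burger, Tsachik Gelander, Alexander Lubotzky and Shahar
Mozes. Counting hyperbolic manifolds. Geom. Funct. Anal., vol. 12, 2002.

\bibitem{Co} Kevin Corlette. Archimedean superrigidity and hyperbolic geometry.
Ann. of Math., vol. 135, 1992.

\bibitem{EG} H\'el\`ene Esnault and Michael Groechenig. Cohomologically rigid
local systems and integrality. Selecta Math., vol. 24, 2018.

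\bibitem{Ge} Tsachik Gelander. Volume versus rank of lattices. J. Reine Angew.
Math., vol. 661, 2011.

\bibitem{GL} Tsachik Gelander and Arie Levit. Counting commensurability classes
of hyperbolic manifolds. Geom. Funct. Anal., vol. 24, 2014.

\bibitem{GS} Mikhail Gromov and Richard Schoen. Harmonic maps into singular
spaces and $p$-adic superrigidity for lattices in groups of rank one. Publ.
Math. IH\'ES, vol. 76, 1992.

\bibitem{LM} Jian-Shu Li and John Millson. On the first Betti number of a
hyperbolic manifold with an arithmetic fundamental group. Duke Math. J.,
vol. 71, 1993.

\bibitem{LR} Darren Long and Alan Reid. Pseudomodular surfaces. J. Reine Angew.
Math., vol. 552, 2002.

\bibitem{LTV} Beicheng Lou, Ser Peow Tan and Anh Duc Vo. Hyperbolic jigsaws and
families of pseudomodular groups, I. Geom. Topol., vol. 22, 2018.

\bibitem{Mc1} Curtis McMullen. Teichm\"uller geodesics of infinite complexity.
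Acta Math., vol. 191, 2003.

\bibitem{Mc2} Curtis McMullen. Billiards, heights, and the arithmetic of
non-arithmetic groups. Invent. Math., vol. 228, 2022.

\bibitem{Mila} Olivier Mila. Nonarithmetic hyperbolic manifolds and trace
rings. Algebr. Geom. Topol., vol. 18, 2018.

\bibitem{Mi} John Millson. On the first Betti number of a constant negatively
curved manifold. Ann. of Math., vol. 104, 1976.

\bibitem{Re} Alan Reid. Traces, lengths, axes and commensurability. Ann. Fac.
Sci. Toulouse Math., vol. 23, no. 5, 2014.

\bibitem{RVV} Pablo Rotondo, Brigitte Vall\'ee and Alfredo Viola. Analysis of
the Continued Logarithm Algorithm. Proceedings of LATIN 2018.
arXiv:1801.10139.

\bibitem{Th} Scott Thomson. Quasi-arithmeticity of lattices in
${\rm PO}(n,1)$. Geom. Dedicata, vol. 180, 2016.

\bibitem{VS} Ernest Vinberg and Osip Shvartsman. Discrete groups of motions of
spaces of constant curvature. In Geometry II, Encyclopaedia Math. Sci.,
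vol. 29, Springer, 1993.

\end{thebibliography}
\end{document}
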